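# Scattering for the KP-II equation with large initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Small solutions of the KP-II equation on the plane are known to behave at large times like solutions of the linear equation. We remove the smallness assumption. Every real solution with initial data in $L^2\cap L^q$, $1\le q<3/2$, scatters in $L^2$, and its asymptotic states at $t=+\infty$ and $t=-\infty$ coincide. No smoothness or zero-mass condition is imposed.

The proof combines the stationary phase method with the isometry of the transform that diagonalizes the evolution. To construct this transform for large data, we show that a Fredholm determinant of the heat operator is never less than one.

## 1. Introduction

### 1.1. Main result

The Kadomtsev–Petviashvili II equation
$$u_t+u_{xxx}+6uu_x+3\partial_x^{-1}u_{yy}=0,\qquad u(0)=u_0, \tag{1.1}$$
has a global solution for every real $u_0\in L^2(\mathbb R^2)$, see [3]. We write $z=(x,y)$, $\zeta=(\xi,\eta)$, $\hat f(\zeta)=\int f e^{-i\zeta\cdot z}dz$, and $\|\cdot\|$ for the norm in $L^2(\mathbb R^2)$. The linear part of (1.1) generates the unitary group
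$$\widehat{S(t)f}=e^{it\omega}\hat f,\qquad \omega(\zeta)=\xi^3-3\eta^2/\xi .$$
It has long been expected that all localized solutions of (1.1) are asymptotically linear; see the book [12]. As far as we know, this has been proved only for small data. We prove it for data of any size.

**Theorem 1.1.** *Let $u_0\in L^2(\mathbb R^2)\cap L^q(\mathbb R^2)$ be real, where $1\le q<3/2$. More generally, let $u_0$ be real and $\hat u_0\in L^2\cap L^r$ for some $r>3$. Then there is a real $u_\infty\in L^2(\mathbb R^2)$ such that*
$$\boxed{\ \lim_{t\to\pm\infty}\|u(t)-S(t)u_\infty\|=0.\ } \tag{1.2}$$
*Moreover, with $s=s[u_0]$ defined in Sect. 1.2,*
$$u(t,x,y)=\frac1{6\pi|t|}\operatorname{Re}\Big(s(a+ib)\,e^{16ib^3t}\Big)+o(1),\qquad a=\frac y{12t},\quad b=\Big(-\frac x{12t}-a^2\Big)^{1/2}. \tag{1.3}$$
*The remainder tends to zero in $L^2(\mathbb R^2)$. The leading term is taken to be zero where the expression under the root is not positive.*

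### 1.2. Isometry of the scattering transform

By interpolation we may fix $r\in(3,6)$. Let $Y$ be the space of real functions with finite norm $\|u\|_Y=\|\hat u\|_2+\|\hat u\|_r$. We use this norm for complex functions as well. Potentials $u$ are always real, and $C_0^\infty$ is dense in $Y$.

For $\lambda=a+ib$, $b\ge0$, set
$$P_\lambda=\partial_y-\partial_x^2-2\lambda\partial_x,\qquad p_\lambda(\zeta)=\xi^2+2b\xi+i(\eta-2a\xi),\qquad \zeta_\lambda=(-2b,-4ab).$$
The symbol $p_\lambda$ of $P_\lambda$ vanishes at $0$ and at $\zeta_\lambda$. We denote by $P_\lambda^{-1}$ the Fourier multiplier $1/p_\lambda$. The Jost solution $m$, the scattering transform $s$ and its linearization $s_0$ are defined by
$$m=1+P_\lambda^{-1}(um),\qquad s[u](\lambda)=\widehat{um}(\zeta_\lambda),\qquad s_0[u](\lambda)=\hat u(\zeta_\lambda). \tag{1.4}$$
Let $D(\lambda)$ be the regularized determinant of the equation for $m$. Precise definitions are given in Sects. 2.4 and 3.2. Below $dA=da\,db$.

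**Theorem 1.2.** *For every $u\in Y$ we have $D(\lambda)\ge1$ in the closed upper half-plane, and*
$$\boxed{\ |s|^2=-\pi^2\Delta_\lambda\log D,\qquad \int_{\mathbb C_+}|s|^2\,b\,dA=\frac{\pi^2}4\|u\|^2.\ } \tag{1.5}$$
*The first relation holds in the sense of distributions on $\mathbb C_+$.*

The passage from Theorem 1.2 to Theorem 1.1 follows an idea of Yafaev [16, Sect. 4]. He finds the evolution generated by a function of a Jacobi operator by stationary phase. He then compares the norm of the result with the norm prescribed by the isometry of the diagonalizing operator. In his setting the asymptotic form of the eigenfunctions is assumed, and the comparison determines their amplitude. In ours the diagonalizing map $u\mapsto s$ is nonlinear, and stationary phase gives only the weak limit of $S(-t)u(t)$. The comparison shows that this limit carries the whole norm, so the convergence is strong. In particular, we need no decay or space-time estimates for the nonlinear solution.

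Theorem 1.2 is proved in Sect. 3 and Theorem 1.1 in Sect. 4.

## 2. The KP-II equation and the heat operator

### 2.1. Basic facts

We use Bourgain's theorem [3] in the following form. For real $u_0\in L^2(\mathbb R^2)$, problem (1.1) has a global solution $u\in C(\mathbb R;L^2)$, unique in the class of [3]. It satisfies
$$\hat u(t)=e^{it\omega}\hat u_0-3i\xi\int_0^te^{i(t-t')\omega}\,\widehat{u^2}(t')\,dt'. \tag{2.1}$$
For each $t$ the map $u_0\mapsto u(t)$ is continuous in $L^2$. If $u_0\in H^k$, then $u\in C(\mathbb R;H^k)$.

The map $\lambda\mapsto\zeta_\lambda$ is a diffeomorphism of $\mathbb C_+$ onto $\{\xi<0\}$, and $d\zeta=8b\,dA$. Put $\mathcal L^2=L^2(\mathbb C_+;b\,dA)$ and $\Omega(\lambda)=\omega(\zeta_\lambda)=8\operatorname{Im}\lambda^3$. Then $s_0$ maps the real functions in $L^2(\mathbb R^2)$ onto $\mathcal L^2$, and
$$\|s_0[u]\|_{\mathcal L^2}=\tfrac\pi2\|u\|,\qquad s_0[S(t)u]=e^{it\Omega}s_0[u]. \tag{2.2}$$
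The Hessian determinant of $\omega$ equals $-36$. Stationary phase for $g\in C_0^\infty(\mathbb C_+)$ and a density argument therefore give
$$\lim_{|t|\to\infty}\ \sup_z\Big|\int_{\mathbb C_+}g\,e^{i\zeta_\lambda\cdot z+it\Omega}dA\Big|=0,\qquad g\in L^1(\mathbb C_+). \tag{2.3}$$

For a Hilbert–Schmidt operator $K$ with eigenvalues $\kappa_j$, one sets $\det_2(I-K)=\prod(1-\kappa_j)e^{\kappa_j}$. This is an analytic function of $K$ in the Hilbert–Schmidt norm. It vanishes exactly when $I-K$ is not invertible, and it obeys Carleman's inequalities
$$|\det{}_2(I-K)|\le e^{\|K\|_{HS}^2/2},\qquad |\det{}_2(I-K)|\,\|(I-K)^{-1}\|\le e^{C(1+\|K\|_{HS}^2)}; \tag{2.4}$$
see [5, Sect. XI.6].

### 2.2. Small data

Hadac, Herr and Koch [8] proved scattering for small data in the scale-invariant space $\dot H^{-1/2,0}$, whose norm is $\||\xi|^{-1/2}\hat u\|_2$. Hayashi and Naumkin [9] obtained decay and asymptotics for small data in weighted spaces. The transform (1.4) and its $\bar\partial$-equation are due to Ablowitz, Bar Yaacov and Fokas [1]. A rigorous theory for small potentials was given by Wickerhauser [15]. Kiselev [11] used this transform to derive formulas of type (1.3) under smallness and regularity assumptions. The coincidence of the two asymptotic states agrees with the formal perturbation theory of Zakharov and Schulman [17].

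### 2.3. Large data

De Bouard and Martel [2] excluded $L^2$-compact solutions travelling to the right. Grinevich and S. P. Novikov [7] observed that the theory of generalized analytic functions solves inverse problems of this kind without smallness; Lemma 3.5 uses their idea. Grinevich [6] proved that the direct problem has no singularities for real, exponentially decaying potentials of any size. The bound $D\ge1$ is a quantitative form of his theorem, and it survives passage to the closure in $Y$. Equations in the spectral parameter for Fredholm determinants go back to Henkin and R. G. Novikov [10].

The closest result for another equation is that of Nachman, Regev and Tataru [13]. They proved a nonlinear Plancherel theorem and large data scattering for the defocusing Davey–Stewartson II equation. For the one-dimensional defocusing cubic Schrödinger equation with $L^2$ data, see the recent paper of Chen [4]. None of the results of Sects. 2.2 and 2.3 is used below.

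### 2.4. Jost solutions

Let $d$ be the distance from $\xi$ to $\{0,-2b\}$. Then
$$|\xi^2+2b\xi|\ge d\max(d,b). \tag{2.5}$$
Consequently,
$$|\{|p_\lambda|<\tau\}|\le8\min(\tau^{3/2},\tau^2/b),\qquad \|1/p_\lambda\|_\nu\le C_\nu b^{3/\nu-2}\quad(3/2<\nu<2). \tag{2.6}$$
Since $r>3$, we can fix $\gamma$ with $\frac14+\frac3{2r}<\gamma<\frac34$. Put $W_\lambda=\max(|p_\lambda|^\gamma,|p_\lambda|)$. Let $\mathcal H_\lambda$ be the Hilbert space of functions $n$ with $\hat n\in W_\lambda^{-1}L^2$, normed by $\|W_\lambda\hat n\|_2$. On this space we define
$$K_\lambda n=P_\lambda^{-1}(un),\qquad D(\lambda)=\det{}_2(I-K_\lambda).$$

**Lemma 2.1.** *Uniformly in $\lambda\in\overline{\mathbb C}_+$,*
$$\|\hat n\|_1\le C\|n\|_{\mathcal H_\lambda},\qquad \|P_\lambda^{-1}f\|_{\mathcal H_\lambda}\le C\|f\|_Y,\qquad \|K_\lambda\|_{HS}\le C(1+b)^{-2/5}\|u\|_Y .$$

*Proof.* The measure in (2.6) is at most $8\tau^{3/2}$, and also at most $8\tau^{19/10}b^{-4/5}$. Both exponents of $\tau$ lie strictly between $2\gamma$ and $2$. Hence $\|1/W_\lambda\|_2\le C(1+b)^{-2/5}$, which gives the first estimate.

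Next, $W_\lambda/|p_\lambda|=\max(|p_\lambda|^{\gamma-1},1)$. Since $(1-\gamma)\frac{2r}{r-2}<\frac32$, this function is uniformly bounded in $L^{2r/(r-2)}(\{|p_\lambda|<1\})$. The second estimate now follows from Hölder's inequality.

Acting on $W_\lambda\hat n$, the operator $K_\lambda$ has the kernel
$$(2\pi)^{-2}\,W_\lambda(\zeta)\,p_\lambda(\zeta)^{-1}\,\hat u(\zeta-\zeta')\,W_\lambda(\zeta')^{-1}.$$
We integrate its squared modulus first in $\zeta$, using the second estimate, and then in $\zeta'$. ∎

In particular, functions in $\mathcal H_\lambda$ are continuous and vanish at infinity.

Let $G_\lambda$ be the convolution kernel of $P_\lambda^{-1}$. Put $e_\lambda(z)=e^{\lambda x+\lambda^2y}$, so that $e_{\bar\lambda}/e_\lambda=e^{i\zeta_\lambda\cdot z}$. Let $\Gamma(z)=(4\pi y)^{-1/2}e^{-x^2/4y}\mathbf 1_{y>0}$ be the heat kernel.

**Lemma 2.2.** *The function $g_\lambda=e_\lambda G_\lambda$ is real, and*
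$$g_\lambda=\Gamma-\frac1{2\pi i}\int_{\bar\lambda}^{\lambda}e_\kappa\,d\kappa. \tag{2.7}$$
*Moreover, $G_\lambda\to0$ in $L^2_{\rm loc}(\mathbb R^2)$ as $|\lambda|\to\infty$ in $\overline{\mathbb C}_+$.*

*Proof.* Put $c=\xi^2+2b\xi$. Integration in $\eta$ gives
$$G_\lambda(z)=\frac1{2\pi}\int e^{i\xi(x+2ay)}\,e^{-cy}(\mathbf 1_{y>0}-\mathbf 1_{c<0})\,d\xi .$$
The substitution $\kappa=\lambda+i\xi$ yields (2.7), whose right-hand side is real.

As a function of $\xi$, the factor $e^{-cy}(\mathbf 1_{y>0}-\mathbf 1_{c<0})$ has total variation at most $4$. By (2.5), its $L^1$ norm is at most $C\min(|y|^{-1/2},(b|y|)^{-1})$. Therefore
$$|G_\lambda(z)|\le C\big(|x+2ay|+|y|^{1/2}+b|y|\big)^{-1}.$$
Thus $\int_{|x|<R}|G_\lambda|^2dx$ is bounded by $C|y|^{-1/2}$ and tends to zero for each $y\ne0$. Dominated convergence completes the proof. ∎

## 3. The scattering transform

### 3.1. Compactly supported potentials

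We write $\partial=\partial/\partial\lambda$ and $\bar\partial=\partial/\partial\bar\lambda$.

**Proposition 3.1.** *Let $u\in C_0^\infty$. Then $D\ge1$. The functions $U=\log D$ and $U_0=-\frac12\operatorname{tr}K_\lambda^2$ are real and smooth on $\overline{\mathbb C}_+$, vanish on $\mathbb R$ and at infinity, and satisfy*
$$-\pi^2\Delta_\lambda U=|s|^2,\qquad -\pi^2\Delta_\lambda U_0=|s_0|^2. \tag{3.1}$$
*For each $z$, the function $m(z,\cdot)$ is smooth on $\overline{\mathbb C}_+$, is real on $\mathbb R$, tends to $1$ at infinity, and satisfies*
$$\bar\partial m=\frac{s}{2\pi i}\,e^{i\zeta_\lambda\cdot z}\,\bar m. \tag{3.2}$$

*Proof.* Let $B$ be a disc containing $\operatorname{supp}u$. The operator $K_\lambda$ is the restriction $\mathcal H_\lambda\to L^2(B)$ followed by the map $f\mapsto P_\lambda^{-1}(uf)$. Both maps are bounded by Lemma 2.1. Their product in the other order is the operator $f\mapsto G_\lambda*(uf)$ on $L^2(B)$, which is similar to
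$$A_\lambda f=g_\lambda*(uf).$$
These three operators have the same non-zero eigenvalues, with algebraic multiplicities. Hence $D=\det_2(I-A_\lambda)$ and $U_0=-\frac12\operatorname{tr}A_\lambda^2$.

By Lemma 2.2, $A_\lambda$ is a real Hilbert–Schmidt operator depending smoothly on $\lambda$. The same lemma shows that $D\to1$, $U_0\to0$ and $m(z,\lambda)\to1$ as $|\lambda|\to\infty$. For real $\lambda$ we have $g_\lambda=\Gamma$. Gronwall's inequality in $y$ then shows that $A_\lambda$ has no non-zero eigenvalues, so that $D=1$, $U_0=0$, and $m$ is real.

According to (2.7), the derivatives of $A_\lambda$ have rank one:
$$(\partial A_\lambda)f=-\frac{e_\lambda}{2\pi i}\int \frac{uf}{e_\lambda}\,dz,\qquad (\bar\partial A_\lambda)f=\frac{e_{\bar\lambda}}{2\pi i}\int\frac{uf}{e_{\bar\lambda}}\,dz,\qquad \bar\partial\partial A_\lambda=0 .$$
Therefore $\bar\partial\partial U_0=-\operatorname{tr}(\bar\partial A_\lambda\,\partial A_\lambda)=-|s_0|^2/4\pi^2$.

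On the set where $D\neq0$, put $\psi=e_\lambda m=(I-A_\lambda)^{-1}e_\lambda$. Then $s=\int u\psi/e_{\bar\lambda}\,dz$. Since $A_\lambda$ is real,
$$\bar\partial\psi=(I-A_\lambda)^{-1}(\bar\partial A_\lambda)\psi=\frac s{2\pi i}\bar\psi .$$
This is (3.2). It holds for all $z$, because $B$ is arbitrary and both sides are continuous in $z$. Further,
$$\frac{\partial D}{D}=-\operatorname{tr}\Big[\big((I-A_\lambda)^{-1}-I\big)\partial A_\lambda\Big]=\frac1{2\pi i}\int u\,(m-1)\,dz .$$
Applying $\bar\partial$ and using (3.2), we obtain $\bar\partial\partial\log|D|=-|s|^2/4\pi^2$.

It remains to show that $D\ge1$. Let $D_\tau$ be the determinant for the potential $\tau u$, $0\le\tau\le1$. It is jointly continuous on $[0,1]\times(\overline{\mathbb C}_+\cup\{\infty\})$. So $\min_\lambda D_\tau$ is continuous in $\tau$, and it equals $1$ at $\tau=0$. If this minimum is positive, then $\log D_\tau$ is superharmonic with zero boundary values, and the minimum equals $1$. By continuity it equals $1$ for all $\tau$. ∎

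### 3.2. General potentials

**Corollary 3.2.** *For all $u\in Y$ and $\lambda\in\overline{\mathbb C}_+$ we have $D(\lambda)\ge1$. Equation (1.4) has a unique solution $m=1+n$ with $n\in\mathcal H_\lambda$. The maps $u\mapsto n\in\mathcal H_\lambda$ and $u\mapsto F:=\widehat{um}\in L^r$ are bounded and Lipschitz on bounded subsets of $Y$, uniformly in $\lambda$.*

*Proof.* The inequality $D\ge1$ extends by density and Lemma 2.1. Then (2.4) bounds $(I-K_\lambda)^{-1}$ in terms of $\|u\|_Y$. The remaining claims follow from the resolvent identity and the formulas $n=(I-K_\lambda)^{-1}P_\lambda^{-1}u$ and $F=\hat u+(2\pi)^{-2}\hat u*\hat n$. ∎

Put $\mathcal KF=(2\pi)^{-2}\hat u*(F/p_\lambda)$. Since $\hat n=F/p_\lambda$, we have $F=\hat u+\mathcal K\hat u+\mathcal K^2F$. For $u\in Y$ we define $s$ almost everywhere by
$$s(\lambda)=\hat u(\zeta_\lambda)+(\mathcal K\hat u)(\zeta_\lambda)+(\mathcal K^2F)(\zeta_\lambda). \tag{3.3}$$
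If $\hat u$ is bounded and is continuous for $\xi\ne0$, then the same is true of $F$, and $s(\lambda)=F(\zeta_\lambda)$.

**Lemma 3.3.** *Let $Q=[a_0,a_0+\beta]\times[\beta,2\beta]$, where $a_0\in\mathbb R$ and $0<\beta\le\beta_0$. Then*
$$\Big(\beta^{-2}\int_Q|s[u]-s[\tilde u]|^r\,dA\Big)^{1/r}\le C\beta^{-3/r}\|u-\tilde u\|_Y, \tag{3.4}$$
*where $C$ depends only on $\beta_0$ and on a bound for $\|u\|_Y+\|\tilde u\|_Y$.*

*Proof.* The three terms in (3.3) are multilinear in $\hat u$ and $F$, and so are the bounds below. By Corollary 3.2, it is therefore enough to estimate the terms themselves.

For any function $H$, the change of variables $\zeta=\zeta_\lambda$ gives
$$\beta^{-2}\int_Q|H(\zeta_\lambda)|^rdA\le\beta^{-3}\|H\|_r^r. \tag{3.5}$$
This takes care of the first term.

For the second term we use the identity $|p_\lambda(\zeta_\lambda-\zeta)|=|p_\lambda(\zeta)|$. It gives
$$|(\mathcal K\hat u)(\zeta_\lambda)|\le C\int_{\xi\ge-b}\frac{|\hat u(\zeta_\lambda-\zeta)\,\hat u(\zeta)|}{|p_\lambda(\zeta)|}\,d\zeta .$$
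If $\xi\ge-b$, then $|\xi+2b|\ge\max(b,|\xi|)$. Hence $|p_{a_0}(\zeta)|\le4|p_\lambda(\zeta)|$ for $\lambda\in Q$. So the integral is at most $4H(\zeta_\lambda)$, where $H=|\hat u|*|\hat u/p_{a_0}|$. By Lemma 2.1, $\|\hat u/p_{a_0}\|_1\le C\|u\|_Y$. Thus $\|H\|_r\le C\|u\|_Y^2$, and (3.5) applies again.

For the third term put $1/\nu=1-3/(2r)$, so that $3/2<\nu<2$. The Hölder and Young inequalities give $\|\mathcal KF\|_{2r}\le\|\hat u\|_r\|F\|_r\|1/p_\lambda\|_\nu$. By Hölder's inequality and (2.6),
$$\|\mathcal K^2F\|_\infty\le\|\hat u\|_r^2\,\|F\|_r\,\|1/p_\lambda\|_\nu^2\le Cb^{2-9/r}\|\hat u\|_r^2\,\|F\|_r .$$
Since $2-9/r>-3/r$, the lemma follows. ∎

### 3.3. Isometry

Let $Z$ be the space
$$\mathcal L^2\ \cap\ L^1\big(\mathbb C_+;(1+|\lambda|)^{-1}dA\big)\ \cap\ L^3_{\rm loc}(\mathbb C_+)$$
with its natural metrizable topology. Its seminorms are unchanged by multiplication by functions of modulus one. The next result, together with Corollary 3.2, contains Theorem 1.2.

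**Theorem 3.4.** *The map $s:Y\to Z$ is continuous, and relations (1.5) hold.*

*Proof.* First let $u\in C_0^\infty$. The superharmonic functions $U$ and $U_0$ vanish on $\mathbb R\cup\{\infty\}$. By the Riesz decomposition they are Green potentials:
$$U(\lambda)=\frac1{2\pi^3}\int_{\mathbb C_+}|s(\mu)|^2\log\Big|\frac{\lambda-\bar\mu}{\lambda-\mu}\Big|\,dA(\mu),$$
and likewise for $U_0$ with $s_0$ in place of $s$. Put $\vartheta_R(\mu)=\min(1,R^2/|\mu|^2)$. Expanding the logarithm in a sine series, we find
$$R\int_0^\pi\log\Big|\frac{Re^{i\phi}-\bar\mu}{Re^{i\phi}-\mu}\Big|\sin\phi\,d\phi=\pi\,\vartheta_R(\mu)\operatorname{Im}\mu .$$

We also have $|U-U_0|\le C\|K_\lambda\|_{HS}^3$. For $\|K_\lambda\|_{HS}\le1/2$ this follows from the power series of the logarithm. Otherwise it follows from $U\ge0$ and (2.4). By Lemma 2.1, $|U-U_0|\le Cb^{-6/5}\|u\|_Y^3$. Integrating over the semicircle, we obtain
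$$\Big|\int(|s|^2-|s_0|^2)\,\vartheta_R\,b\,dA\Big|\le CR^{-1/5}\|u\|_Y^3. \tag{3.6}$$
Letting $R\to\infty$ gives $\|s\|_{\mathcal L^2}=\|s_0\|_{\mathcal L^2}$. Combining this equality with (3.6), we get
$$\int|s|^2(1-\vartheta_R)\,b\,dA\le\int|s_0|^2(1-\vartheta_R)\,b\,dA+CR^{-1/5}\|u\|_Y^3. \tag{3.7}$$
By Lemma 3.3 and Fatou's lemma, (3.7) holds for all $u\in Y$.

Now let $u_j\to u$ in $Y$. Lemma 3.3 gives $s[u_j]\to s[u]$ in $L^3_{\rm loc}$. For dyadic $\beta\le R$, the strip $|a|\le R$, $\beta\le b\le2\beta$ is covered by $CR/\beta$ squares $Q$. On this strip, (3.4) yields
$$\int|s[u_j]-s[u]|\,dA\le CR\beta^{1-3/r}\|u_j-u\|_Y,\qquad \int|s[u_j]-s[u]|^2\,b\,dA\le CR\beta^{2-6/r}\|u_j-u\|_Y^2. \tag{3.8}$$
Both exponents of $\beta$ are positive. Summing over $\beta$, we get convergence in $L^1$ and in $\mathcal L^2$ on bounded subsets of $\mathbb C_+$. By (3.7), the $\mathcal L^2$ norms over $|\lambda|>2R$ are small uniformly in $j$ when $R$ is large. Thus $s[u_j]\to s[u]$ in $\mathcal L^2$. Both relations (1.5) now extend from $C_0^\infty$ to $Y$.

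Finally, consider any disc of radius $R\ge2$. By (3.8) with $u_j$ replaced by $0$, which is uniform under translations in $a$, the integral of $|s|$ over the part $b<1/R$ of the disc is at most $CR^{3/r}$. By the Cauchy–Schwarz inequality, the integral over the remaining part is at most $C(R\log R)^{1/2}\le CR^{3/r}$. Summation over dyadic radii gives
$$\int_{|\mu-\lambda|>R}\frac{|s(\mu)|}{|\mu-\lambda|}\,dA(\mu)\le CR^{3/r-1}, \tag{3.9}$$
uniformly in $\lambda$ and on bounded subsets of $Y$. Taking $\lambda=0$, we obtain convergence in the weighted space $L^1$. ∎

### 3.4. A representation of Jost solutions

The following form of the similarity principle [14] controls $m$ by $|s|$ alone. This matters because $|s|$ is conserved by the flow, while $\|u\|_Y$ is not.

**Lemma 3.5.** *Let $u\in C_0^\infty$ and $z\in\mathbb R^2$. Then $m(z,\cdot)=e^h$, where*
$$h(\lambda)=\frac1\pi\int_{\mathbb C_+}\Big(\frac{f(\mu)}{\lambda-\mu}+\frac{\overline{f(\mu)}}{\lambda-\bar\mu}\Big)dA(\mu),\qquad f(\mu)=\frac{s(\mu)}{2\pi i}\,e^{i\zeta_\mu\cdot z}\,e^{\overline{h(\mu)}-h(\mu)}. \tag{3.10}$$

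*Proof.* Put $f=\bar\partial m/m$ where $m\ne0$, and $f=0$ elsewhere. By (3.2), $\bar\partial m=fm$ and $|f|\le|s|/2\pi$. The function $s$ is bounded, since $|s|\le\|u\|_1\sup|m|$.

Define $h$ by the integral in (3.10). By (3.9), $h$ is bounded and continuous on $\overline{\mathbb C}_+$. It is real on $\mathbb R$, belongs to $H^1_{\rm loc}(\mathbb C_+)$, and satisfies $\bar\partial h=f$. Moreover, $h(ib)\to0$ as $b\to\infty$. Indeed, the region $|\mu-ib|>R$ is controlled by (3.9), while on $|\mu-ib|\le R$ the function $s$ is bounded and its $L^2$ norm tends to zero.

Thus $me^{-h}$ is bounded and holomorphic in $\mathbb C_+$, and continuous and real on $\mathbb R$. By reflection and Liouville's theorem it is constant. Letting $\lambda\to i\infty$ shows that the constant is $1$. The formula for $f$ now follows from (3.2). ∎

## 4. Behavior at large times

### 4.1. Stationary phase

We first compare $s$ with $s_0$ by testing them against an oscillating function. The potential in the next lemma is arbitrary, and $t$ is only a parameter.

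**Lemma 4.1.** *Let $\chi\in C_0^\infty(\mathbb C_+)$, $\Lambda=\operatorname{supp}\chi$, and $u\in C_0^\infty$. Suppose that $|m-1|\le\varepsilon\le1$ on $\mathbb R^2\times\Lambda$. Then, for $T=|t|\ge1$,*
$$\Big|\int\chi\,e^{-it\Omega}(s-s_0)\,dA\Big|\le C\|u\|\big(\varepsilon+T^{-1/2}\|u\|\big), \tag{4.1}$$
*where $C$ depends only on $\chi$.*

*Proof.* Put $n=m-1$, $\sigma=e^{-it\Omega}s$, and $E=\lambda x+\lambda^2y-4\lambda^3t$. Then $\bar E-E=i\zeta_\lambda\cdot z+it\Omega$. The integral in (4.1) equals $\int uw\,dz$, where
$$w(z)=\int\chi\,e^{E-\bar E}\,n\,dA .$$
Equation (3.2) reads $\bar\partial n=(2\pi i)^{-1}\sigma e^{\bar E-E}\bar m$.

*Step 1: integration by parts.* Primes denote derivatives in $\lambda$. Set
$$N=\Big(1+\frac{|E'|^2}T\Big)^{1/2},\qquad \rho=\frac{E'}{TN^2},\qquad L\varphi=N^{-2}\varphi+\bar\partial(\rho\varphi).$$
We have $1=N^{-2}+\rho\,\overline{E'}$ and $\bar\partial e^{E-\bar E}=-\overline{E'}e^{E-\bar E}$. So for $\varphi\in C_0^\infty(\mathbb C_+)$,
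$$\int\varphi\,e^{E-\bar E}n\,dA=\int(L\varphi)\,e^{E-\bar E}n\,dA+\frac1{2\pi i}\int\rho\varphi\,\sigma\bar m\,dA .$$
Using this identity twice, we get $w=w_1+w_2+w_3$, where
$$w_1=\frac1{2\pi i}\int\rho\chi\,\sigma\bar m\,dA,\qquad w_2=\frac1{2\pi i}\int\rho(L\chi)\,\sigma\bar m\,dA,\qquad w_3=\int(L^2\chi)\,e^{E-\bar E}n\,dA .$$

*Step 2: the terms $w_2$ and $w_3$.* The function $E'=x+2\lambda y-12\lambda^2t$ vanishes at $z=tv(\lambda)$, where $v(\lambda)=(-12|\lambda|^2,12a)$. The map $v$ is injective on $\mathbb C_+$ and has Jacobian $288b$. For $\lambda\in\Lambda$ we have $|E'|\asymp|z-tv(\lambda)|$. Consequently,
$$\sup_{\lambda\in\Lambda}\int N^{-3}dz\le CT,\qquad \sup_z\int_\Lambda N^{-3}dA\le CT^{-1}. \tag{4.2}$$
By the Schur test, the kernel $N^{-3}$ defines an operator $L^2(\Lambda)\to L^2(\mathbb R^2)$ of norm $O(1)$. The kernel $T^{-1}N^{-2}$ defines an operator of Hilbert–Schmidt norm $O(T^{-1/2})$.

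On $\Lambda$ we also have $|E''|\le C(T+|E'|)$ and $|E'''|=24T$. With $H=1+T^{1/2}/N$, the chain rule gives
$$|\nabla_\lambda^kN^{-2}|\le CN^{-2}H^k,\qquad |\nabla_\lambda^k\rho|\le CT^{-1/2}N^{-1}H^k,\qquad k=0,1,2 .$$
Put $\Theta=T^{-1/2}N^{-1}H=N^{-2}+T^{-1/2}N^{-1}$. Then $|L\chi|\le C\Theta$, $|\nabla_\lambda L\chi|\le C\Theta H$, and $|L^2\chi|\le C\Theta^2$. Hence
$$|\rho L\chi|\le C(T^{-1/2}N^{-3}+T^{-1}N^{-2}),\qquad |L^2\chi|\le C(N^{-3}+T^{-1}N^{-2}).$$
By (1.5), $\|\sigma\|_{L^2(\Lambda)}\le C\|u\|$. Since $|m|\le2$ and $|n|\le\varepsilon$, we conclude that
$$\|w_2\|\le CT^{-1/2}\|u\|,\qquad \|w_3\|\le C\varepsilon .$$

*Step 3: the term $w_1$.* This term does not oscillate and need not be small in $L^2$. We pair it with $u$ and use the equation $um=P_\lambda n$:
$$\overline{\int u\bar m\rho\,dz}=\int(P_\lambda n)\,\bar\rho\,dz=\int n\,(2\lambda\partial_x-\partial_y-\partial_x^2)\bar\rho\,dz. \tag{4.3}$$
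To justify the second equality, insert a smooth cutoff at $|z|\sim R$. For fixed $t$ we have $\rho=O(|z|^{-1})$ and $\nabla_z\rho=O(|z|^{-2})$. The terms containing derivatives of the cutoff are therefore $O(\sup_{|z|\ge R}|n|)$, which tends to zero.

The operator $2\lambda\partial_x-\partial_y$ annihilates $E'$ and maps $\overline{E'}$ to $4ib$. Thus
$$(2\lambda\partial_x-\partial_y)\bar\rho=4ib\,T^{-1}N^{-4},\qquad |\partial_x^2\bar\rho|\le CT^{-3/2}N^{-3}.$$
By (4.2), both functions have $L^1(\mathbb R^2)$ norm $O(1)$. So (4.3) is $O(\varepsilon)$, and
$$\Big|\int uw_1\,dz\Big|\le C\varepsilon\|\sigma\|_{L^1(\Lambda)}\le C\varepsilon\|u\| .$$
Together with Step 2, this proves (4.1). ∎

### 4.2. Asymptotic linearity

In this subsection we suppose that
$$u_j\in C_0^\infty,\qquad |t_j|\to\infty,\qquad \sigma_j:=e^{-it_j\Omega}s[u_j]\to\sigma\ \text{ in }Z. \tag{4.4}$$
No bound on $\|u_j\|_Y$ is assumed. Let $m_j$ be the Jost solution for $u_j$.

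**Lemma 4.2.** *Under assumption (4.4), $m_j\to1$ uniformly on $\mathbb R^2\times\Lambda$ for every compact set $\Lambda\subset\mathbb C_+$.*

*Proof.* Take arbitrary points $z_j$ and write $m_j(z_j,\cdot)=e^{h_j}$ as in Lemma 3.5. The density in (3.10) is
$$f_j=\frac{\sigma_j}{2\pi i}\,e^{\bar h_j-h_j}\,e^{i\zeta_\mu\cdot z_j+it_j\Omega}.$$
It is bounded in $L^3_{\rm loc}$ and in $L^1((1+|\mu|)^{-1}dA)$. The Cauchy transform of a compactly supported $L^3$ function is Hölder continuous, with a bound in terms of its $L^3$ norm. So the $h_j$ are uniformly bounded and equicontinuous on compact subsets of $\mathbb C_+$.

Let $h$ be the locally uniform limit of a subsequence, and fix $\lambda\in\mathbb C_+$. Along this subsequence, the functions of $\mu$
$$\frac{\sigma_je^{\bar h_j-h_j}}{\lambda-\mu}\qquad\text{and}\qquad\frac{\sigma_je^{\bar h_j-h_j}}{\bar\lambda-\mu}$$
converge in $L^1(\mathbb C_+)$. This follows from (4.4) and dominated convergence, since $|e^{\bar h_j-h_j}|=1$. By (2.3), both terms of the integral in (3.10) tend to zero. Thus $h=0$, and the whole sequence $h_j$ tends to zero locally uniformly. As the points $z_j$ were arbitrary, the lemma follows. ∎

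**Theorem 4.3.** *Under assumption (4.4), $e^{-it_j\Omega}s_0[u_j]\to\sigma$ in $\mathcal L^2$.*

*Proof.* By (2.2) and (1.5),
$$\|e^{-it_j\Omega}s_0[u_j]\|_{\mathcal L^2}=\tfrac\pi2\|u_j\|=\|\sigma_j\|_{\mathcal L^2}\to\|\sigma\|_{\mathcal L^2}. \tag{4.5}$$
In particular, the norms $\|u_j\|$ are bounded. Lemmas 4.1 and 4.2 show that $\sigma_j-e^{-it_j\Omega}s_0[u_j]\to0$ in the sense of distributions on $\mathbb C_+$. Hence $e^{-it_j\Omega}s_0[u_j]\to\sigma$ weakly in $\mathcal L^2$. By (4.5), the convergence is strong. ∎

### 4.3. Proof of the main result

Let $u_0\in Y$. By the Hausdorff–Young inequality, this covers the case $u_0\in L^2\cap L^q$, $q<3/2$. Define the real function $u_\infty\in L^2$ by
$$s_0[u_\infty]=s[u_0].$$

Take any sequence with $|t_j|\to\infty$. Choose real $\phi_j$ with $\hat\phi_j\in C_0^\infty(\{\xi\ne0\})$ and $\phi_j\to u_0$ in $Y$. Let $v_j$ be the solution of (1.1) with initial data $\phi_j$. By the continuity of the flow in $L^2$, we can arrange that $\|v_j(t_j)-u(t_j)\|\to0$.

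According to Proposition A.1, $v_j(t_j)\in Y$ and
$$e^{-it_j\Omega}s[v_j(t_j)]=s[\phi_j].$$
By Theorem 3.4, the right-hand side tends to $s[u_0]$ in $Z$. Using the same theorem, choose $u_j\in C_0^\infty$ so close to $v_j(t_j)$ in $Y$ that $\|u_j-u(t_j)\|\to0$ and (4.4) holds with $\sigma=s[u_0]$. Theorem 4.3 and (2.2) give $S(-t_j)u_j\to u_\infty$ in $L^2$. This proves (1.2).

It remains to check (1.3) with $S(t)u_\infty$ in place of $u(t)$. The phase $\zeta\cdot z+t\omega(\zeta)$ has stationary points only if $z=tv(\lambda)$ for some $\lambda\in\mathbb C_+$. They are $\pm\zeta_\lambda$, and the critical values are $\pm16b^3t$. The Hessian has determinant $-36t^2$ and signature zero. If $s_0[u_\infty]\in C_0^\infty(\mathbb C_+)$, the stationary phase formula gives (1.3) with an error $O(t^{-2})$ for $|z|\le C|t|$ and a rapidly decreasing error elsewhere. This error tends to zero in $L^2$. Since $dz=288t^2b\,dA$, the leading term of (1.3) is a bounded real-linear map of $s\in\mathcal L^2$ into $L^2(\mathbb R^2)$, uniformly in $t$. The general case follows by density. ∎

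### 4.4. Examples and comments

**Example 4.4.** Theorem 1.1 applies if $|u_0(z)|\le C(1+|z|)^{-\alpha}$ with $\alpha>4/3$, or if $(1+|z|)^\delta u_0\in L^2$ with $\delta>1/3$. In particular, it covers all real Schwartz functions. Among them are the Gaussians, which do not belong to $\dot H^{-1/2,0}$ for any non-zero amplitude.

**Remark 4.5.** By (1.3), the $L^2$ norm of $u(t)$ over a unit disc tends to zero, uniformly in the position of the disc. So $Y$ contains no solitary waves or breathers of (1.1), whatever their velocity. For the KP-I equation the analogous theorem is false, since its lump solitons decay like $|z|^{-2}$.

**Remark 4.6.** The scaling $u\mapsto\kappa^2u(\kappa^3t,\kappa x,\kappa^2y)$ preserves the $L^{3/2}$ norm. Thus Theorem 1.1 covers every exponent $q$ below the scale-invariant one. We do not treat $q=3/2$ or general large data in $\dot H^{-1/2,0}$, and the proof gives no rate of convergence in (1.2).

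## Appendix A. Evolution of the scattering data

The following law is classical [1]. We verify it for large data in our setting.

**Proposition A.1.** *Let $u_0$ be real and $\hat u_0\in C_0^\infty(\{\xi\ne0\})$. Then $u(t)\in Y$ and $s[u(t)]=e^{it\Omega}s[u_0]$ for all $t$.*

*Proof.* Let $\mathcal Y$ be the class of functions whose Fourier transforms are continuous for $\xi\ne0$ and are bounded by $C_k(1+|\zeta|)^{-k}$ for every $k$. All bounds below are locally uniform in $t$.

Since $u\in C(\mathbb R;H^k)$ for all $k$, all spatial derivatives of $u^2$ lie in $C(\mathbb R;L^1)$. Formula (2.1) then shows that $\partial_x^{-1}u\in\mathcal Y$. Hence $u$, $u_t$ and $w=\partial_x^{-1}u_y$ belong to $\mathcal Y$. By dominated convergence, $u\in C^1(\mathbb R;Y)$.

Fix $\lambda\in\mathbb C_+$. By Corollary 3.2 and the formula for $n$ in its proof, $n\in C^1(\mathbb R;\mathcal H_\lambda)$. If $(1+|\zeta|)^k\hat n\in L^1$, then $(1+|\zeta|)^kF\in L^1\cap L^\infty$. Since $1/p_\lambda$ is locally integrable and is $O(|\zeta|^{-1})$ at infinity, this gives $(1+|\zeta|)^{k+1}\hat n\in L^1$. By induction, $um\in\mathcal Y$, and all spatial derivatives of $n$ lie in $\mathcal H_\lambda$.

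Equation (1.1) states that the operators
$$\partial_y-\partial_x^2-u\qquad\text{and}\qquad M=\partial_t+4\partial_x^3+6u\partial_x+3u_x+3w$$
commute. The first of them annihilates $e^Em$, where $E=\lambda x+\lambda^2y-4\lambda^3t$. Therefore $\varphi=e^{-E}M(e^Em)$ satisfies $P_\lambda\varphi=u\varphi$. Explicitly,
$$\varphi=n_t+4\big((\partial_x+\lambda)^3-\lambda^3\big)n+g,\qquad g=6u(\partial_x+\lambda)m+3(u_x+w)m\in\mathcal Y .$$
Thus $\varphi\in\mathcal H_\lambda$ and $\varphi=K_\lambda\varphi$. Since $D(\lambda)\ne0$, we get $\varphi=0$.

Multiplying $\hat\varphi$ by $p_\lambda$, we obtain
$$F_t=-4\big((\lambda+i\xi)^3-\lambda^3\big)F-p_\lambda\hat g .$$
It follows that, for almost all $\zeta$ near $\zeta_\lambda$,
$$F(t,\zeta)=e^{-4t((\lambda+i\xi)^3-\lambda^3)}F(0,\zeta)+O(|p_\lambda(\zeta)|).$$
The functions $F(t,\cdot)$ are continuous at $\zeta_\lambda$. At this point $p_\lambda=0$ and $\lambda+i\xi=\bar\lambda$. Since $-4(\bar\lambda^3-\lambda^3)=i\Omega$, the proposition follows. ∎
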